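\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Rmk}[thm]{Remark}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\I}{\mathcal I}
\newcommand{\G}{\mathcal G}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sg}{\mathsf g}
\newcommand{\sh}{\mathsf h}
\newcommand{\sm}{\mathsf m}
\newcommand{\sk}{\mathsf k}
\newcommand{\pr}{\mathsf s}
\newcommand{\bo}{b_\circ}
\newcommand{\xo}{\xi_\circ}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Instantaneous Loss of All Sobolev Regularity, Everywhere,\\ for the Stable 2D Boussinesq Equations with $H^2$ Data}
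\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the two-dimensional inviscid Boussinesq equations near the stable profile $-x_2$, with the fluid initially at rest. For any $T>0$ we construct a density perturbation, arbitrarily small in $H^2$, for which exactly one weak solution on $[0,T]$ satisfies the energy inequality. This solution is continuous and conserves energy. At every time $t\in(0,T]$, neither its density nor its velocity belongs to $W^{s,1}(B)$, for any $s>0$ and any disk $B$. In particular there is no $H^1$ solution, even for a short time. Bianchini and Mart\'inez-Zoroa had constructed a solution that leaves $H^2$, stays in $H^1$, and is classical away from one point. Our result holds in $B^2_{2,q}$ for every $q>1$, which is optimal.

The proof nests three plane waves, each of which makes the next one grow during a short burst. The main tool is a gluing lemma that inserts a wave of nearly critical energy in an unstable background and keeps control of the solution up to time $T$.
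\end{abstract}

\tableofcontents

\section{Introduction}

We study the inviscid Boussinesq system in the plane,
\begin{equation}\label{eq:B}
\begin{cases}
\partial_t\rho+u\cdot\nabla\rho=0,\\
\partial_tu+u\cdot\nabla u+\nabla p=-\rho e_2,\\
\dv u=0,
\end{cases}
\end{equation}
for a density $\rho$, a velocity $u$ and a pressure $p$. The state $(\rho,u)=(-x_2,0)$ is steady and linearly stable. We perturb the density only:
\begin{equation}\label{eq:data}
\rho(0,x)=-x_2+\rho_{\rm in}(x),\qquad u(0,x)=0.
\end{equation}
With $\rho_{\rm s}=\rho+x_2$ and a modified pressure, \eqref{eq:B} becomes the \emph{stable} Boussinesq system
\begin{equation}\label{eq:SB}
\partial_t\rho_{\rm s}+u\cdot\nabla\rho_{\rm s}=u_2,\qquad
\partial_tu+u\cdot\nabla u+\nabla p_{\rm s}=-\rho_{\rm s}e_2,\qquad \dv u=0.
\end{equation}
We call $(\rho,u)$ an \emph{admissible solution} on $[0,T]$ if $(\rho_{\rm s},u)\in C_w([0,T];L^2(\R^2))$ solves \eqref{eq:data}--\eqref{eq:SB} in distributions and
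\begin{equation}\label{eq:energy}
\|\rho_{\rm s}(t)\|_{L^2}^2+\|u(t)\|_{L^2}^2\le\|\rho_{\rm in}\|_{L^2}^2,\qquad t\in[0,T].
\end{equation}

\subsection{Motivations and existing literature}

The system is locally well posed in $H^s$ for $s>2$ and ill posed in $H^2$. We ask how much regularity a solution with $H^2$ data can lose, where, and for how long.

\medskip
\noindent\textbf{Previous results on the Boussinesq equations.}
The local theory in Sobolev spaces goes back to \cite{CN}. It extends to the critical Besov space $B^2_{2,1}$; see \cite{LWZ}, and \cite{AFK} for the stratified system. Finite-time singularities have been constructed from $C^{1,\alpha}$ data \cite{CH,EP} and in the presence of a force \cite{CLM,AB}. Below the critical regularity, norm inflation in Besov spaces was proved in \cite{LY,CX}.

\medskip
\noindent\textbf{Ill-posedness at critical regularity.}
Bourgain and Li \cite{BL} proved strong ill-posedness of the Euler equations in critical Sobolev spaces. For the Boussinesq system, ill-posedness in the Lipschitz scale was obtained in \cite{EM,BHI}. The work closest to ours is that of Bianchini and Mart\'inez-Zoroa \cite{BM}, which builds on their paper with C\'ordoba on the porous medium equation \cite{BCM}. They construct data \eqref{eq:data}, small in $H^2$, whose solution has infinite $H^2$ norm on some interval $(0,T_\epsilon]$. That solution keeps a $C^1$ density and a continuous vorticity, is classical away from the origin, and is unique among $H^1$ solutions. They expect it to remain in $H^{2-\delta}$ for every $\delta>0$.

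An instantaneous loss of a fixed positive number of derivatives is known for the 2D Euler equations \cite{CMO} and for SQG \cite{CMX}. In both works the data are supercritical, and the loss tends to zero as the regularity of the data approaches the critical one.

\medskip
\noindent\textbf{Novelty of this work.}
We show that critical data can lose \emph{all} their derivatives, on every open set and at every positive time up to any prescribed $T$.

Near a chosen particle we first create a thin, almost horizontal layer with a large unstable density gradient. During a short burst this layer amplifies a second wave. One parameter is tuned so that, at some instant, the second wave is horizontal and carries no vorticity. This produces a much stronger burst, which amplifies a third wave. The third wave has a frequency $\lambda$ so high that all the other parameters are of size $\lambda^{o(1)}$. Its amplitude grows from less than $\lambda^{-2}$ to $\lambda^{-o(1)}$, and then stays at that level.

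Several ideas are borrowed. Plane waves on affine flows are classical \cite{CC}. Adding many scales at a small critical cost is the device of \cite{BL,BCM,BM}. Nested layers that amplify one another come from the program of C\'ordoba and Mart\'inez-Zoroa; see \cite{CLM,AB}, and \cite{Dai,Zheng} for unforced versions for the porous medium equation. From the Euler construction announced in \cite{OAI} we take the idea of maintaining a one-sided bound on the pressure Hessian by means of an asymmetric profile, and of using it to control the mean flow through a boundary value problem in time. We treat the phase as an independent variable as in \cite{JMR}, and we let the mean flow transport it as in \cite{Che}. No theorem from these works is used.

The new ingredients are a gluing lemma that allows gradients of size $\lambda^{1-o(1)}$ (Lemma \ref{lem:glue}), a version of the mean flow estimate that needs the pressure bound only near one particle (Lemma \ref{lem:inverse}), the tuned burst of Section \ref{sec:iter}, and a way to restart the construction at any point, even inside earlier waves (Lemma \ref{lem:undo}).

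\subsection{Main result}

Recall that $B^2_{2,2}=H^2$ and that $B^2_{2,q}$ increases with $q$.

\begin{thm}[Total loss of regularity from critical data near the stable profile]\label{thm:main}
Let $T>0$, $\epsilon>0$ and $1<q\le2$. There is $\rho_{\rm in}$ with $\|\rho_{\rm in}\|_{B^2_{2,q}(\R^2)}\le\epsilon$ for which \eqref{eq:B}--\eqref{eq:data} has an admissible solution $(\rho,u)$ on $[0,T]$ with the following properties.
\begin{enumerate}[{\rm(i)}]
\item \textbf{Regularity:} $(\rho+x_2,u)\in C([0,T];L^2\cap C_b(\R^2))$, and equality holds in \eqref{eq:energy}.
\item \textbf{Instantaneous total loss:} for every $t\in(0,T]$, every $s>0$ and every open disk $B\subset\R^2$,
\[
\rho(t)\notin W^{s,1}(B)\qquad\text{and}\qquad u(t)\notin W^{s,1}(B).
\]
\item \textbf{Uniqueness:} every admissible solution with the same data on an interval $[0,T']\subset[0,T]$ coincides with $(\rho,u)$.
\end{enumerate}
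\end{thm}

\begin{Rmk}[\textbf{Non existence}]
A weak solution with $(\rho+x_2,u)\in L^\infty([0,T'];H^1)$ conserves energy, so it is admissible. Hence our data have no such solution for any $T'>0$. In particular they have no solution in the class in which \cite{BM} proves existence and uniqueness.
\end{Rmk}

\begin{Rmk}[\textbf{Optimality}]
By {\rm(ii)}, $\rho(t)$ and $u(t)$ belong to no space $H^s(B)$ or $C^s(B)$ with $s>0$. The case $s=0$ is excluded by \eqref{eq:energy}, and the case $q=1$ by local well-posedness in $B^2_{2,1}$.
\end{Rmk}

\begin{Rmk}[\textbf{The initial data}]
The data of \cite{BM} are also $C^1$. We make no such claim, since our construction uses large initial gradients. Theorem \ref{thm:main} does not contradict the subcritical persistence expected in \cite{BM} for the solution built there. It shows that such persistence fails for general $H^2$ data.
\end{Rmk}

\subsection{Conventions and notation}

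\begin{itemize}
\item $T$ and $q$ are fixed. A dot is a time derivative, and $\I f(t)=\int_0^tf$. We write $v^\perp=(-v_2,v_1)$ and $\hat v=v/|v|$.
\item $B_r(x)$ is a disk, and $S_r=\{y\in\mathbb C^2:|\operatorname{Im}y_1|,|\operatorname{Im}y_2|<r\}$.
\item We fix a small $\kappa>0$ depending only on $T$, with $\kappa(1+T)\le10^{-2}$. The constant implied in $O(\kappa^3)$ depends only on $T$.
\item An \emph{exponent} $C$ is an absolute constant, and an exponent $C_q$ depends only on $q$. Multiplicative constants, including those in $\lesssim$ and $\asymp$, may depend on $T$ and on the objects declared fixed.
\end{itemize}

\section{Constructing a deformation along a trajectory}

This section concerns ordinary differential equations only. If $X$ is the flow of a smooth solution, then $\ddot X=-\nabla p(t,X)-\rho(0,\cdot)e_2$. Differentiating with respect to the label leads to the following notion, in which $F$, $G$ and $\Pi$ stand for $\nabla X$, $\nabla\rho(0)$ and $\nabla^2p$.

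\subsection{Jets and plane waves}

\begin{Def}
A \emph{jet} is a pair $J=(F,G)\in C^4([0,T];SL_2(\R))\times\R^2$ such that $F(0)=\Id$, $\dot F(0)=\dddot F(0)=0$, and
\[
\Pi_J:=-(\ddot F+e_2G^T)F^{-1}
\]
is symmetric. We set $\|J\|=\|F\|_{C^4}+|G|$ and, for a vector $\bo$, $J\bo=(F\bo,G\cdot\bo)$.
\end{Def}

Given a jet $J$, a \emph{direction} $\bo\ne0$ and an \emph{amplitude} $\alpha\in\R$, put
\[
(b,c)=J\bo,\qquad \xo=-\bo^\perp,\qquad \xi=-b^\perp=F^{-T}\xo,
\]
and solve
\begin{equation}\label{eq:wave}
\partial_t(|b|^2\dot\gamma)=-b_2\Theta,\qquad\Theta=\alpha-c\gamma,\qquad\gamma(0)=\dot\gamma(0)=0.
\end{equation}
We call $\Delta=(\gamma\,b\,\xo^T,\ \alpha\xo)$ the corresponding \emph{wave} on $J$. It is linear in $\alpha$ and locally Lipschitz in $J$. Multiplying $\bo$ by a constant has the same effect as multiplying $\alpha$ by it, so we may normalize $\bo$ when convenient. With $\Omega=|b|^2\dot\gamma$ we have
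\begin{equation}\label{eq:ode}
\dot\Omega=-b_2\Theta,\qquad\dot\Theta=-c\,|b|^{-2}\Omega .
\end{equation}
We denote the propagator of this system by $\mathcal U(t,s)$.

\begin{lem}\label{lem:wave}
The pair $J+\Delta$ is a jet, $\Delta\bo=0$, and
\begin{equation}\label{eq:varpi}
\Pi_{J+\Delta}=\Pi_J+\varpi\,\hat\xi\hat\xi^T,\qquad\varpi=\Theta b_1+2\dot\gamma\det(b,\dot b).
\end{equation}
The wave on $J+\Delta$ with direction $\bo$ and amplitude $-\alpha$ is $-\Delta$.
\end{lem}

\begin{proof}
The new matrix $F(\Id+\gamma\bo\xo^T)$ has determinant one, and \eqref{eq:wave} gives the conditions at $t=0$. Since $\ddot b=-\Pi_Jb-ce_2$, formula \eqref{eq:varpi} is equivalent to
\[
\ddot\gamma b+2\dot\gamma\dot b+\Theta e_2+\varpi|b|^{-2}\xi=0.
\]
The component along $b$ is \eqref{eq:wave}, and the component along $\xi$ is the definition of $\varpi$. The last claim holds because $(b,c)$ is unchanged.
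\end{proof}

\subsection{Persistence of the amplitude}

An upper bound on $\Pi_J$ prevents a wave from decaying once it has grown.

\begin{lem}\label{lem:amp}
Assume $\Pi_J\le\kappa^2$ on $[0,T]$ and $\alpha>0$. Then $\phi=|b|\Theta$ satisfies $\dot\phi(0)=0$ and
\begin{equation}\label{eq:Q}
\ddot\phi=Q\phi,\qquad Q=\frac{\partial_t^2|b|}{|b|}+\frac{cb_2}{|b|^2}=|\partial_t\hat b|^2-\Pi_J\hat b\cdot\hat b\ge-\kappa^2 .
\end{equation}
Moreover, with $R=\dot\phi/\phi$, $\Lambda\geq 0$ and $0\le s<t\le T$:
\begin{enumerate}[{\rm(i)}]
\item $\phi>0$, $R\ge-\kappa$, and $\phi(s)\le2\phi(t)$;
\item if $Q\le\Lambda^2$ on $[s,t]$, then $R(t)\le\Lambda+1/(t-s)$;
\item if $Q\ge\Lambda^2\ge1$ on $[s,t]$, then $\phi(t)\ge\frac14e^{\Lambda(t-s)}\phi(s)$;
\item if $|\bo|=1$, then $|\mathcal U(t,s)|\lesssim\|J\|^Cw(t)/w(s)$, where $w(t)=\max_{[0,t]}\phi\,/\max_{[0,T]}\phi$.
\end{enumerate}
\end{lem}

\begin{proof}
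By \eqref{eq:ode}, $\partial_t(|b|^2\dot\Theta)=cb_2\Theta$. This gives the first expression for $Q$, and the equation for $\ddot b$ gives the second. We have $\dot R=Q-R^2$ and $R(0)=0$. Comparison with $-\kappa\tan\kappa t$ and with $\Lambda+1/(t-s)$ proves (i) and (ii). For (iii), compare $\phi/\phi(s)$ with $\cosh\Lambda(t-s)-\kappa\sinh\Lambda(t-s)$.

For (iv), note that $|R|\le\kappa+\sup|Q|^{1/2}\lesssim\|J\|^C$. If $(\tilde\Omega,\tilde\Theta)$ solves \eqref{eq:ode}, then $\tilde\phi=|b|\tilde\Theta$ solves the same equation as $\phi$. Hence
\[
\tilde\phi(t)=\frac{\phi(t)}{\phi(s)}\Big(\tilde\phi(s)+(\partial_t\tilde\phi-R\tilde\phi)(s)\int_s^t\frac{\phi(s)^2}{\phi(\tau)^2}\,d\tau\Big).
\]
By (i) this bounds $\tilde\Theta$, and one integration bounds $\tilde\Omega$.
\end{proof}

\subsection{Prepared jets and removal of a wave}

\begin{Def}
A jet is \emph{prepared} if
\[
\|J-(\Id,0)\|<\kappa^3,\qquad\ddot F_{21}(0)=0,\qquad\partial_t^4F_{21}>0\ \text{ on }[0,T].
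\]
We denote by $\G$ the set of jets that become prepared after finitely many waves are added in succession.
\end{Def}

\begin{lem}\label{lem:G}
The set $\G$ is open in the set of jets, is invariant under the addition of waves, and contains the jet $(\Id,-e_2)$ of the stable state.
\end{lem}

\begin{proof}
Invariance follows from the last claim of Lemma \ref{lem:wave}. On any jet, the wave with direction $e_2$ and amplitude $\alpha$ changes $\ddot F_{21}(0)$ by $-\alpha$. So one small wave makes any jet near a prepared jet prepared, and $\G$ is open.

A wave with direction $e_1$ takes $(\Id,-e_2)$ to $(\Id,k^2e_2)$, where $k^2=\kappa^3/2$. On this jet, a wave with direction $(\cos\vartheta,\sin\vartheta)$, $\sin\vartheta\neq0$, adds to $F_{21}$ an arbitrary multiple of $\cosh(kt\sin\vartheta)-1$. Two waves of size $\varepsilon$, with $\sin\vartheta=1$ and $\sin\vartheta=\frac12$, therefore give
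\[
F_{21}=\varepsilon\big(\cosh kt-1-4(\cosh\tfrac{kt}2-1)\big)+O(\varepsilon^2)\quad\text{in }C^4.
\]
For small $\varepsilon>0$, a last wave with direction $e_2$ and amplitude $O(\varepsilon^2)$ makes this jet prepared.
\end{proof}

The next lemma removes a wave of any size. Note that no bound on $\|\tilde J\|$ is assumed.

\begin{lem}\label{lem:undo}
Let $J,\tilde J$ be jets, with $\|J\|\le P$ and $\|(\tilde J-J)\bo\|\le\varepsilon$ for a unit vector $\bo$. There is $K=K(P,T)$ such that, if $K\varepsilon\le1$, some wave $\tilde\Delta$ on $\tilde J$ satisfies $\|\tilde J+\tilde\Delta-J\|\le K\varepsilon$. If $\Pi_J\le\kappa^2$, one can take $K\lesssim P^C$.
\end{lem}

\begin{proof}
Put $d=F\xo$, so that $\det(d,b)=1$. For any pair $(F,G)$ with $\det F=1$, the symmetry of $\Pi$ is equivalent to the vanishing of the defect
\[
\mathfrak d=\ddot d\cdot b+(G\cdot\xo)b_2-\ddot b\cdot d-cd_2.
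\]
Adding $(\gamma b\xo^T,\alpha\xo)$, with arbitrary $\gamma$ and $\alpha$, changes the defect by $\partial_t(|b|^2\dot\gamma)+b_2(\alpha-c\gamma)$.

Let $(\tilde b,\tilde c)=\tilde J\bo$. Define a pair $J^\sharp$ by $J^\sharp\bo=(\tilde b,\tilde c)$ and $J^\sharp\xo=(d/\det(d,\tilde b),G\cdot\xo)$. It has determinant one and lies within $O(P^C\varepsilon)$ of $J$. Its defect $\mathfrak d$ is $O(P^C\varepsilon)$ in $C^2$. We solve
\[
\partial_t(|\tilde b|^2\dot\psi)-\tilde c\,\tilde b_2\psi=-\mathfrak d,\qquad\dot\psi(0)=0.
\]
In general we impose $\psi(0)=0$ and use Gr\"onwall's lemma. If $\Pi_J\le\kappa^2$, we impose $\psi(T)=0$ instead. The equation reads $(\partial_t^2-\tilde Q)(|\tilde b|\psi)=-\mathfrak d/|\tilde b|$, where $\tilde Q\ge Q-O(P^C\varepsilon)\ge-2\kappa^2$ by \eqref{eq:Q}. This boundary value problem is coercive, so $\|\psi\|_{C^4}\lesssim P^C\varepsilon$.

Now add $(\gamma\tilde b\xo^T,\alpha\xo)$ to $J^\sharp$, with $\gamma=\psi-\psi(0)$ and $\alpha=-\tilde c\,\psi(0)$. The result is within $K\varepsilon$ of $J$. Like $\tilde J$, it has determinant one, zero defect, $F(0)=\Id$, $\dot F(0)=0$, and the value $(\tilde b,\tilde c)$ on $\bo$. Hence it differs from $\tilde J$ by a wave.
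\end{proof}

\section{Inner and outer approximations}

We now realize waves by exact solutions, localized near the particle with label $y=0$.

\begin{Def}
Let $(\rho,u)$ solve \eqref{eq:B}, with $(\rho+x_2,u)\in C^\infty([0,T];H^\infty)$ and $u(0)=0$. Let $X$ be its flow and $J(y)=(\nabla X(\cdot,y),\nabla\rho(0,y))$. The solution is \emph{regular of size $(P,r)$}, where $r\le1$, if $J$ extends holomorphically to $S_r$ with $\|J\|\le P$.

It is \emph{$P_0$-tame} if there is $R_0\ge0$ such that, for real $y$,
\begin{equation}\label{eq:tame}
\|J(y)\|\le P_0\ \text{ if }|y|\ge R_0,\qquad\Pi_{J(y)}\le\kappa^2\ \text{ if }|y|<2^{n_0}R_0 .
\end{equation}
The integer $n_0=n_0(P_0,T)$ is chosen in Lemma \ref{lem:inverse}. The \emph{distance} between two regular solutions is
\[
\|\rho^+(0)-\rho(0)\|_{B^2_{2,q}}+\|(X^+-X,\ \rho^+-\rho,\ u^+-u)\|_{L^\infty([0,T]\times\R^2)} .
\]
\end{Def}

For real $y$, $J(y)$ is a jet, because the equations give $\partial_t^2u(0)=0$. Also, $J(y)\to(\Id,-e_2)$ as $|y|\to\infty$. In this section $P_0$ is fixed and $P$ is large in terms of $P_0$, $T$ and $q$.

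\subsection{The linearized equation}

Let $\sg=F^TF$ and $\sh=F^Te_2$. Let $\omega$ be the vorticity as a function of the label, so that $(F^T\dot F-\dot F^TF)v=\omega v^\perp$. Let $\PP$ be the Leray projector and $\mathcal H=L^2([0,T];\PP L^2)$. After integration in time, the linearized equation is governed by the operator $\mathcal L:\mathcal H\times L^2\to\mathcal H$,
\[
\mathcal L(v,\varrho_0)=\PP\big[\sg v+\I\big(\omega v^\perp+(\varrho_0-G\cdot\I v)\sh\big)\big].
\]
Here $\varrho_0$ is the perturbation of the initial density. Solving with $\varrho_0=0$ may cost $\exp(P^C)$. The freedom to choose $\varrho_0$ makes the cost polynomial.

\begin{lem}\label{lem:inverse}
There is $n_0=n_0(P_0,T)$ such that, for every $P_0$-tame regular solution of size $(P,r)$, we have $\|(\mathcal L\mathcal L^*)^{-1}\|\le P^C$.
\end{lem}

\begin{proof}
Take $\beta,\beta'\in H^1([0,T];\PP L^2)$ with $\beta(T)=0$. Then
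\[
\big\langle\mathcal L(\dot\beta',-G\cdot\beta'(0)),\dot\beta\big\rangle
=\mathcal Q(\beta',\beta):=\iint\sg\dot\beta'\cdot\dot\beta-\omega(\dot\beta')^\perp\cdot\beta+(G\cdot\beta')(\sh\cdot\beta).
\]
Integrating $\partial_t(F\beta\cdot\dot F\beta)$ over $[0,T]$, and using $\dot F(0)=0$ and the definition of $\Pi$, we get
\begin{equation}\label{eq:action}
\mathcal Q(\beta,\beta)=\iint|\partial_t(F\beta)|^2-\Pi F\beta\cdot F\beta .
\end{equation}
Let $[\beta]^2=\iint|\partial_t(F\beta)|^2+|F\beta|^2$ and $\mathfrak m=\sup_{\beta'}\mathcal Q(\beta',\beta)/[\beta']$. The norm $[\cdot]$ is equivalent to that of $H^1_tL^2$ up to $P^C$. So it suffices to prove $[\beta]\lesssim\mathfrak m$. The constants below depend only on $P_0$ and $T$.

If $R_0=0$, the map $v\mapsto\mathcal L(v,0)$ is a Volterra perturbation of the positive operator $\PP\sg\PP$, with bounded coefficients. It has a bounded inverse, and the claim follows.

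Let $R_0>0$. One of the annuli $A=\{2^jR_0<|y|<2^{j+1}R_0\}$, $0\le j<n_0$, satisfies $[\beta]_A^2\le[\beta]^2/n_0$. Write $\beta=\nabla^\perp\psi$, where $\psi$ has zero mean on $A$. Let $\chi_A$ be a standard cutoff, equal to $1$ on the inner side of $A$ and to $0$ on the outer side. Put
\[
\beta_{\rm int}=\nabla^\perp(\chi_A\psi),\qquad\beta_{\rm ext}=\beta-\beta_{\rm int}.
\]
By Poincar\'e's inequality, $[\beta_{\rm int}]_A+[\beta_{\rm ext}]_A\lesssim[\beta]_A$. By \eqref{eq:tame} and \eqref{eq:action},
\[
[\beta_{\rm int}]^2\lesssim\mathcal Q(\beta_{\rm int},\beta)-\mathcal Q(\beta_{\rm int},\beta_{\rm ext})\lesssim\mathfrak m[\beta_{\rm int}]+[\beta]_A^2 .
\]
For the outer part, let $\tilde{\mathcal Q}$ be the form obtained by replacing $J$ with $(\Id,0)$ in $B_{R_0}(0)$. Its coefficients are bounded. The Volterra argument gives $\beta'$ with $\tilde{\mathcal Q}(\beta',\beta_{\rm ext})=\|\dot\beta_{\rm ext}\|_{\mathcal H}^2$ and $\|\beta'\|_{H^1_tL^2}\lesssim\|\dot\beta_{\rm ext}\|_{\mathcal H}$. Decompose $\beta'$ using the same annulus. The integrands of $\tilde{\mathcal Q}(\beta',\beta_{\rm ext})$ and $\mathcal Q(\beta'_{\rm ext},\beta)$ agree outside $A$. Hence
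\[
[\beta_{\rm ext}]\lesssim\|\dot\beta_{\rm ext}\|_{\mathcal H}\lesssim\mathfrak m+[\beta]_A .
\]
Altogether $[\beta]\lesssim\mathfrak m+n_0^{-1/2}[\beta]$, and we take $n_0$ large.
\end{proof}

\subsection{Gluing a wave}

We measure the loss of regularity by duality.

\begin{Def}
A scalar or vector function $f$ is \emph{$(\eta,h)$-rough at $x$} if there is a vector field $V\in C^1_c(B_\eta(x))$ with $|V|\le h$, $|\dv V|\le1$ and $\big|\int f\dv V\big|\ge h^\eta$.
\end{Def}

From now on $\delta=P^{-L}$, where $L$ is a large absolute constant. The exponents $C$ do not depend on $L$. It is essential that the next lemma puts no upper bound on $\lambda$.

\begin{lem}\label{lem:glue}
Let $(\rho,u)$ be a $P_0$-tame regular solution of size $(P,r)$, and put $\ell=\delta r$. Let $\Delta$ be a wave on $J(0)$ with unit direction $\bo$ and amplitude $\alpha$. Let $w:[0,T]\to(0,1]$ be continuous and nondecreasing, and assume
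\[
|\mathcal U(t,s)|\le P\frac{w(t)}{w(s)}\quad(s\le t),\qquad\lambda\ge\delta^{-1},\qquad0<a\le\delta,\qquad|\alpha|\le\lambda a\,w(0).
\]
Then there is a regular solution $(\rho^+,u^+)$ with the following properties.
\begin{enumerate}[{\rm(a)}]
\item Its jets are holomorphic on $S_{r^+}$, where $r^+=r/\lambda^3$, and
\begin{equation}\label{eq:form}
\begin{gathered}
J^+(y)=J(y)+\pr(y)\Delta+E(y),\qquad|\pr|\le2\ \text{ on }S_{r^+},\\
-1/P\le\pr(y)\le1\quad\text{and}\quad|\pr(y)|\le e^{-|y|^2/\ell^2}\quad\text{for }y\in\R^2 .
\end{gathered}
\end{equation}
Moreover $\pr(0)=1$, and $\|E\|\le\lambda a\delta^{1/13}$ and $\|E\bo\|\le P^Ca$ on $S_{r^+}$.
\item We have $\rho^+(0)-\rho(0)=\ell\varphi(\cdot/\ell)$ with $\|\varphi\|_{H^3}\le a+P^C\lambda^2|\alpha|$. Also $|(X^+-X,\rho^+-\rho,u^+-u)|\le\ell$.
\item Let $\sqrt\delta\le\eta\le1$ and $\lambda\ge(a\ell)^{-4/\eta}$. If $|\Theta(t)|$ and $|\dot\gamma(t)b(t)|$ are at least $\lambda a/P$, then $\rho^+(t)$ and $u^+(t)$ are $(\eta,1/\lambda)$-rough at $X(t,0)$.
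\item For fixed $P,r,\bo,w,\lambda,a$, the jets $J^+$ depend continuously on $(J,\alpha)$, for uniform convergence on $[0,T]\times S_{r^+}$ and $[0,T]\times S_r$ respectively.
\end{enumerate}
\end{lem}

\begin{proof}
We rescale by $(\rho,u,X)\mapsto\ell^{-1}(\rho,u,X)(t,\ell\,\cdot)$, which preserves \eqref{eq:B}. The jets are now bounded by $P$ on $S_{1/\delta}$. By Cauchy's estimates, each spatial derivative of $F,G,\sg,\sh,\omega$ gains a factor $\delta$.

\medskip\noindent\textbf{Step 1: The equations in a moving frame.}
Let $\bar v$ be divergence free, and let $\Xi=z+\zeta(t,z)$ solve $\partial_t\Xi=M\bar v$, $\zeta(0)=0$, where $M=\nabla\Xi$. Then $\Xi$ is the inverse of the flow of $-\bar v$, so it preserves area. Put $\Phi=X\circ\Xi$. We look for a solution of the form
\begin{equation}\label{eq:ansatz}
(u^+-u)\circ\Phi=\nabla\Phi\,v,\qquad(\rho^+-\rho)\circ\Phi=\varrho .
\end{equation}
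The momentum equation says that the one-form $(\partial_t+\mathrm{Lie}_u)(u\cdot dx)+\rho\,dx_2$ is closed. We subtract this identity for the two solutions and pull back by $\Phi$. With $v^*=v-\bar v$, the equations become $\dv v=0$ and
\begin{equation}\label{eq:pull}
(\partial_t+\mathrm{Lie}_{v^*})(\tilde\sg v)+\tilde\omega v^\perp+\varrho\tilde\sh\ \text{ is a gradient},\qquad
\partial_t\varrho+v^*\cdot\nabla\varrho+\tilde G\cdot v=0 .
\end{equation}
Here $\mathrm{Lie}_vf=v\cdot\nabla f+f_j\nabla v_j$, and
\[
\tilde\sg=M^T(\sg\circ\Xi)M,\quad\tilde\omega=\omega\circ\Xi,\quad\tilde\sh=M^T(\sh\circ\Xi),\quad\tilde G=M^T(G\circ\Xi).
\]

We let $v$ and $\varrho$ depend on an extra variable $\theta\in\R/2\pi\mathbb Z$, which will be set equal to $\lambda\xo\cdot z$. So $\nabla$ is replaced by $D=\nabla+\lambda\xo\partial_\theta$, where $\nabla$ and $\dv$ now act on $z$ only. Let $\PP$ be the Leray projector for $D$. Write $\bar f$ for the mean of $f$ in $\theta$, and $f^*=f-\bar f$. We choose the frame velocity $\bar v$ to be the mean of $v$.

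The constraint $D\cdot v=0$ gives $\lambda\xo\cdot v^*=-\partial_\theta^{-1}\dv v^*$. Therefore
\[
v^*\cdot D=\mathcal D:=v^*\cdot\nabla-(\partial_\theta^{-1}\dv v^*)\partial_\theta ,
\]
and $\lambda$ has disappeared from the transport term. Also,
\[
(\tilde\sg v)_jDv^*_j=D\big(\tfrac12\tilde\sg v^*\cdot v^*+\tilde\sg\bar v\cdot v^*\big)-\tfrac12v^*_iv^*_j\nabla\tilde\sg_{ij}-v^*_j\nabla(\tilde\sg\bar v)_j .
\]
We treat $\sm=M-\Id$ as a separate unknown. It then suffices to find $W=(v,\varrho,\zeta,\sm)$ with $v=\PP v$ and
\begin{equation}\label{eq:sys}
\begin{gathered}
\PP\big[\sg v+\I(\omega v^\perp+\varrho\sh)+N_1\big]=0,\qquad\varrho=\varrho(0)-\I(G\cdot v)-N_2,\\
\zeta=\I(M\bar v),\qquad\sm=\I\nabla(M\bar v),
\end{gathered}
\end{equation}
where
\begin{align*}
N_1&=(\tilde\sg-\sg)v+\I\big[\mathcal D(\tilde\sg v)-\tfrac12v^*_iv^*_j\nabla\tilde\sg_{ij}-v^*_j\nabla(\tilde\sg\bar v)_j+(\tilde\omega-\omega)v^\perp+\varrho(\tilde\sh-\sh)\big],\\
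N_2&=\I\big[\mathcal D\varrho+(\tilde G-G)\cdot v\big].
\end{align*}
We expand the compositions with $\Xi$ in Taylor series in $\zeta$. Three features of $N_1$ and $N_2$ will be used. Every term is at least quadratic in $W$, contains a factor $v$ or $\varrho$, and is independent of $\lambda$. Every term of $N_i^*$ contains a factor $v^*$ or $\varrho^*$. Each factor carries at most one derivative, and derivatives occur only under $\I$.

\medskip\noindent\textbf{Step 2: Analytic norms.}
For $j\in\mathbb Z^3$, let $\square_j$ project onto the $z$-frequencies in $(j_1,j_2)+[0,1)^2$ and the $\theta$-frequency $j_3$. Write $|j|$ for the $\ell^1$ norm. For $0<\sigma\le1$ set
\[
\|f\|_\sigma=\sum_je^{\sigma|j|}\|\square_jf\|_{C_tL^2},\qquad
|f|_\sigma=\sup_{t,\ z\in S_\sigma,\ |\operatorname{Im}\theta|<\sigma}\frac{e^{\sigma|\operatorname{Re}z|}\,|f(t,z,\theta)|}{w(t)} .
\]
The second norm is used for holomorphic functions. The first is an algebra norm, up to a constant, and controls the supremum on the same complex domain. For $\sigma'<\sigma$ we have $\|f\|_{\sigma'}\lesssim(\sigma-\sigma')^{-C}|f|_\sigma$. When $\sigma$ is reduced to $\sigma'$, a derivative in either norm, or a factor $|z|$ in the second, costs $O(1/(\sigma-\sigma'))$.

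Let $\mathcal T$ be an operator on $L^2$ that commutes with translations in $\theta$. Suppose that its conjugates by translations in $z$ extend holomorphically to translations in $S_4$, with norm at most $K$. Using an imaginary translation adapted to the signs of $j-j'$, we get
\begin{equation}\label{eq:offdiag}
\|\square_j\mathcal T\square_{j'}\|\lesssim Ke^{-3|j-j'|}.
\end{equation}
So $\mathcal T$ is bounded by $O(K)$ for $\|\cdot\|_\sigma$ and for the norms of Step 4. This applies to multiplication by the coefficients and their derivatives, so the Taylor series above converge. It also applies, with $K=P^C$, to
\[
\mathcal B=(\PP\sg\PP)^{-1}\PP\qquad\text{and}\qquad\mathcal R=\mathcal L^*(\mathcal L\mathcal L^*)^{-1}.
\]
Indeed, conjugating these operators amounts to translating their coefficients. A bounded imaginary translation changes the coefficients by at most $P^C\delta$. The inverses persist by a Neumann series, since $\sg\ge P^{-C}$ and by Lemma \ref{lem:inverse}. For $\mathcal R$, \eqref{eq:offdiag} holds in $L^2$ in time. If $(v,\varrho_0)=\mathcal Rf$, the identity
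\[
v=\mathcal B\big[f-\I\big(\omega v^\perp+(\varrho_0-G\cdot\I v)\sh\big)\big]
\]
then gives $\|\mathcal Rf\|_\sigma\le P^C\|f\|_\sigma$.

\medskip\noindent\textbf{Step 3: An approximate solution with exponentially small error.}
We write
\[
v^*=\bo U+\lambda^{-1}\nabla^\perp\partial_\theta^{-1}U=\lambda^{-1}D^\perp\partial_\theta^{-1}U,
\]
where $U$ is a scalar with $\bar U=0$. The oscillating part of the first equation in \eqref{eq:sys} says that the oscillating part of the bracket is annihilated by
\[
\mathcal Cf=\lambda^{-1}\partial_\theta^{-1}D^\perp\cdot f=\bo\cdot f+\lambda^{-1}\partial_\theta^{-1}\nabla^\perp\cdot f .
\]
We freeze the coefficients at $z=0$. The oscillating equations become
\begin{equation}\label{eq:osc}
|b|^2U+\I(b_2\varrho^*)=\mathcal N_1,\qquad\varrho^*-\varrho^*(0)+c\,\I U=\mathcal N_2 .
\end{equation}
The right-hand sides consist of $-\mathcal CN_1^*$ and $-N_2^*$, and of terms linear in $(U,\varrho^*)$ with at most two derivatives. The coefficients of the linear terms are at most $P^C\delta(1+|z|)$. The left-hand side is the integrated form of \eqref{eq:ode}. Since $w$ is nondecreasing, its inverse with $\varrho^*(0)=0$ is bounded by $P^C$ in $|\cdot|_\sigma$.

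The mean equations are satisfied if
\begin{equation}\label{eq:mean}
(\bar v,\bar\varrho(0))=\mathcal R\PP\big(\I(\bar N_2\sh)-\bar N_1\big),\qquad\bar\varrho=\bar\varrho(0)-G\cdot\I\bar v-\bar N_2 .
\end{equation}

We now choose the profile. With $n_1=\lceil P\rceil+1$, let
\[
\chi(z)=e^{-z\cdot z},\qquad f_P(\theta)=\frac2{n_1-1}\sum_{k=1}^{n_1-1}\Big(1-\frac k{n_1}\Big)\frac{\sin k\theta}k .
\]
The function $1+(n_1-1)f_P'$ is the Fej\'er kernel. Hence $-1/P\le f_P'\le1=f_P'(0)$ on $\R$, and $|f'_P(\theta)|\le e^{n_1|\operatorname{Im}\theta|}$. Define $W_0$ by
\[
U_0=\lambda^{-1}\dot\gamma\,\chi f_P,\qquad\varrho_0^*=\lambda^{-1}\Theta\,\chi f_P,
\]
with all other components zero. It solves \eqref{eq:osc} with zero right-hand sides. We use the norm
\[
\langle W\rangle_\sigma=|(U,\varrho^*)|_\sigma+\|(\bar v,\bar\varrho)\|_\sigma+\delta^{1/2}\|(\zeta,\sm)\|_\sigma .
\]
By hypothesis $\langle W_0\rangle_{1/P}\le P^{C_0}a$, with $C_0$ absolute.

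Equations \eqref{eq:osc}, \eqref{eq:mean} and the second line of \eqref{eq:sys}, with $\varrho^*(0)=\varrho_0^*(0)$, take the form $W=W_0+\mathcal K(W)$, where $\mathcal K(0)=0$. On the ball $\langle W\rangle_\sigma\le2P^{C_0}a$ we claim that
\begin{equation}\label{eq:lip}
\langle\mathcal K(W)-\mathcal K(W')\rangle_{\sigma'}\le\Big(\frac P{\sigma-\sigma'}\Big)^C\delta^{1/2}\,\langle W-W'\rangle_\sigma .
\end{equation}
The linear terms of $\mathcal N_i$ carry a factor $\delta$. On the ball, $(U,\varrho,\bar v)$ is $O(P^{C_0}\delta)$ and $(\zeta,\sm)$ is $O(P^{C_0}\delta^{1/2})$. In a difference of nonlinear terms, a difference of $(v,\varrho)$ is therefore multiplied by $O(P^C\delta^{1/2})$, and a difference of $(\zeta,\sm)$ by $O(P^C\delta)$. The oscillating factor in $N_i^*$ supplies the weight needed for $|\cdot|_{\sigma'}$. Finally, the equations for $\zeta$ and $\sm$ gain $\delta^{1/2}$ from the definition of the norm. Together with Step 2, this proves \eqref{eq:lip}.

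Let $K=P^{C_1}$, with the absolute constant $C_1$ chosen in Step 4, and let $n=\lceil K^2\rceil$. We iterate $W_{k+1}=W_0+\mathcal K(W_k)$ exactly $n$ times, starting at $\sigma=1/P$ and losing $1/(8nP)$ each time. For $L$ large, the factor in \eqref{eq:lip} is at most $\delta^{1/3}$. Hence
\begin{equation}\label{eq:Wn}
\langle W_n-W_0\rangle_{3/(4P)}\le P^Ca\delta^{1/3},\qquad\langle W_n-W_{n-1}\rangle_{3/(4P)}\le a\delta e^{-n}.
\end{equation}
So $W_n$ solves \eqref{eq:osc}, \eqref{eq:mean} and the equations for $\zeta,\sm$ up to $P^Cae^{-n}$ in $\|\cdot\|_{2/(3P)}$.

It follows that $W_n$ solves \eqref{eq:sys} up to $P^Cae^{-n}$ in $\|\cdot\|_{3/(5P)}$. Indeed, at $z$-frequencies of modulus at most $\lambda/2$, the Fourier transforms satisfy $|\widehat{\PP f^*}|\le2|\widehat{\mathcal Cf^*}|$. At higher frequencies, the reduction of the radius gains a factor $e^{-\lambda/(40P)}\le e^{-n}$.

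\medskip\noindent\textbf{Step 4: The exact solution.}
We fix $\varrho(0)=\varrho_n(0)$ and solve forward in time. The first equation in \eqref{eq:sys} is equivalent to
\[
v=-\mathcal B\big[\I(\omega v^\perp+\varrho\sh)+N_1\big],
\]
so \eqref{eq:sys} is a fixed point problem. Let $\sigma(t)$ decrease linearly from $1/(2P)$ to $1/(4P)$, and set
\[
\tn f_i=\sum_j(1+|j|)^i\sup_te^{\sigma(t)|j|-Kt}\|\square_jf(t)\|_{L^2},\qquad i=0,1 .
\]
Direct integration gives
\[
\tn{\I f}_1\le K^{-1}\tn f_1,\qquad\tn{\I f}_1\lesssim P\tn f_0 .
\]
We work in the ball of radius $e^{-KT}a\delta$ around $W_n$, for the norm $\tn{(v,\varrho)}_1+\delta^{1/2}\tn{(\zeta,\sm)}_1$. On this ball, the same norm without the factor $e^{-Kt}$ is at most $P^Ca$. We use the first inequality for the linear terms in the equations for $v$ and $\varrho$. We use the second for all other integrated terms, where it recovers the one derivative that is lost. The term $(\tilde\sg-\sg)v$ loses no derivative. Counting powers of $\delta$ as in \eqref{eq:lip}, the map has Lipschitz constant at most
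\[
P^C(K^{-1}+\delta^{1/2}),
\]
with $C$ independent of $C_1$. We choose $C_1$, and then $L$, so that this is at most $\frac12$. The center of the ball is moved by at most $P^Cae^{-n}\le\frac12e^{-KT}a\delta$. Hence there is a fixed point $W$. It has $v(0)=0$, because $\zeta(0)=\sm(0)=0$.

By \eqref{eq:Wn},
\begin{equation}\label{eq:lead}
\big\|(v,\varrho)-\lambda^{-1}(\dot\gamma\bo,\Theta)\chi f_P\big\|_{1/(4P)}\le P^Ca\delta^{1/3}.
\end{equation}
The second line of \eqref{eq:sys} improves the bound on $(\zeta,\sm)$ to $P^Ca$. We now differentiate \eqref{eq:sys} in time, inverting $\Id+\mathcal B(\tilde\sg-\sg)$ by a Neumann series and reducing the radius at each step. Since $F\in C^4$, this gives $\|\partial_t^kW\|_{1/(8P)}\le P^Ca$ for $k\le4$. Interpolating with \eqref{eq:lead}, on the complex domain of radius $1/(8P)$ we get
\begin{equation}\label{eq:C3}
v=\lambda^{-1}\dot\gamma\bo\chi f_P+O(P^Ca\delta^{1/12})\ \text{ in }C^3_t,\qquad\zeta=O(P^Ca\delta^{1/12})\ \text{ in }C^4_t .
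\end{equation}
The traces on $\theta=\lambda\xo\cdot z$ belong to $C^1_tH^\infty(\R^2)$ and solve \eqref{eq:pull}. So \eqref{eq:ansatz} defines a solution of \eqref{eq:B} with $u^+(0)=0$. It is smooth in time by the equations.

\medskip\noindent\textbf{Step 5: Proof of (a), (b) and (d).}
The initial perturbation is
\[
\varphi(z)=\lambda^{-1}\alpha\chi(z)f_P(\lambda\xo\cdot z)+\bar\varrho(0,z),
\]
and \eqref{eq:lead} gives the $H^3$ bound. Let $(Y,\vartheta)(t,z,\theta)$ be the flow of the vector field $\mathcal D$. This field is $O(P^Ca)$. So the flow is holomorphic on the domain of radius $1/(16P)$, and is within $P^Ca$ of the identity in $C^4_t$. The new particle flow $X^+$ is the trace of $X\circ\Xi\circ Y$ on $\theta=\lambda\xo\cdot z$. By \eqref{eq:C3}, Taylor's formula and $\chi(z)(F(z)-F(0))=O(P\delta)$,
\[
X\circ\Xi\circ Y=X+\lambda^{-1}\gamma\,b\,\chi f_P+O(P^Ca\delta^{1/12})\quad\text{in }C^4_t .
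\]
Apply $D$ to this identity and to $\varrho(0)$, use Cauchy's estimates, and undo the scaling. This gives \eqref{eq:form} with
\[
\pr(y)=\chi(y/\ell)f_P'(\lambda\xo\cdot y/\ell),\qquad\|E\|\le P^C\lambda a\delta^{1/12}.
\]
Since $\bo\cdot D=\bo\cdot\nabla$ does not contain $\lambda$, we also have $\|E\bo\|\le P^Ca$. This proves (a). The differences in (b) are at most $P^Ca\ell$.

The construction consists of finitely many continuous operations and a uniform contraction. Under the bound $\|J\|\le P$, uniform convergence implies convergence in $C^3_t$. This proves (d).

\medskip\noindent\textbf{Step 6: Proof of (c).}
Fix $0\le\chi_1\in C_c^\infty(B_1(0))$, not identically zero, with $|\chi_1|+|\nabla\chi_1|\le1$. Let $V_0=\lambda^{-1}\chi_1\cos(\lambda\xo\cdot z)\xo$. Let $V$ be its push-forward by the map $z\mapsto x=\ell\Phi(t,z)$ to the original variables. This map has Jacobian $\ell^2$, so $\dv V(x)=\dv V_0(z)$. Moreover $|V|\le1/\lambda$, and $V$ is supported within distance $\sqrt\delta$ of the particle with label $0$.

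The coefficient of $\sin\theta$ in $f_P$ is $2/n_1$. Using \eqref{eq:lead}, and integrating by parts in the oscillating terms, we obtain
\[
\Big|\int(\rho^+-\rho)\dv V\Big|\ge\ell^3aP^{-3},\qquad\Big|\int\rho\dv V\Big|=\Big|\int V\cdot\nabla\rho\Big|\le P^C\ell^3/\lambda .
\]
Hence $|\int\rho^+\dv V|\ge(a\ell)^4\ge\lambda^{-\eta}$. On the support of $\chi_1$ we have $\nabla\Phi\,\bo=b+O(P^C\delta)$, so the same argument applies to $u^+$.
\end{proof}

\subsection{Splitting a wave and control of the pressure}

A wave that is not amplified can still be inserted at a small cost, by spreading it over many scales. This is the only place where $q>1$ is used.

\begin{lem}\label{lem:split}
Let $(\rho,u)$ be regular of size $(P,r)$. Let $\Delta$ be a wave on $J(0)$ with unit direction, such that $|\alpha|$, $\|\Delta\|$ and $|\mathcal U|$ are at most $P$. Assume that every regular solution satisfying \eqref{eq:form} with $\|E\|\le1/P$ is $P_0$-tame. Then there is such a solution with $\pr(0)=1$ and $\log(r/r^+)\le P^{C_q}$, at distance at most $1/P$ from $(\rho,u)$. It depends continuously on $(J,\alpha)$ as in Lemma \ref{lem:glue}{\rm(d)}.
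\end{lem}

\begin{proof}
Let $\delta_1=(4P)^{-L}$ and $N\ge P$. We apply Lemma \ref{lem:glue} $N$ times in succession, with $4P$ in place of $P$, direction $\bo$, amplitude $\alpha/N$, and
\[
w=1,\qquad\lambda=1/\delta_1,\qquad a=P\delta_1/N .
\]
The scales are $\ell_i=\delta_1^{3i-2}r$. We check the hypotheses inductively. Since $\Delta\bo=0$, the bound on $E\bo$ shows that $(b,c)$ drifts by at most $P^C\delta_1$ in total. So the propagator stays below $2P$, and each new wave is within $P^C\delta_1/N$ of $\Delta/N$. After $k$ steps the jets are
\[
J+\frac1N\sum_{i\le k}\pr_i\,\Delta+E,\qquad\|E\|\le P\delta_1^{1/13}+P^C\delta_1\le1/P .
\]
They are bounded by $4P$ and satisfy \eqref{eq:form}. Hence the solution is tame and we can continue.

The initial perturbation is $\sum_i\ell_i\varphi_i(\cdot/\ell_i)$, with $\|\varphi_i\|_{H^3}\le P^C\delta_1^{-2}/N$. The Littlewood--Paley block at frequency $2^k$ of the $i$-th term has $H^2$ norm
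\[
\lesssim\min\big\{(2^k\ell_i)^2,(2^k\ell_i)^{-1}\big\}\|\varphi_i\|_{H^3}.
\]
The scales are lacunary, so Schur's test bounds the $B^2_{2,q}$ norm of the sum by $N^{1/q-1}P^C\delta_1^{-2}$. We take $N$ to be a large power of $P$, depending on $q$. The uniform differences add up to at most $2\delta_1$.
\end{proof}

\begin{lem}\label{lem:press}
Let $J$ have size $(P,r)$, and let $J^+$ satisfy \eqref{eq:form} with $\|E\|\le1/P$. Assume that $\|J(y)\|\le P^{1/4}$ on $\R^2$, that $\|\Delta\|\le P^{1/4}$, and that $\varpi\le P^{-1/4}$ on $[0,T]$. Then $\Pi_{J^+(y)}\le\Pi_{J(y)}+O(P^{-1/4})$ for all $y\in\R^2$.
\end{lem}

\begin{proof}
Replacing $F^{-1}$ by the adjugate matrix makes $\Pi$ a quadratic polynomial in $J$. So $E$ contributes $O(P^{-3/4})$. Also $|\pr(y)|\,\|J(y)-J(0)\|\lesssim P\delta$ by Cauchy's estimates. Applying \eqref{eq:varpi} to the wave $\pr(y)\Delta$ on $J(0)$, we get
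\[
\Pi_{J^+(y)}-\Pi_{J(y)}=\pr(y)\varpi\,\hat\xi\hat\xi^T+O(P^{-3/4}).
\]
We conclude because $-1/P\le\pr\le1$ and $|\varpi|\lesssim P^{1/2}$.
\end{proof}

\section{Iterative construction}\label{sec:iter}

\subsection{The inductive step}

\begin{lem}\label{lem:ind}
Let $(\rho,u)$ be a regular solution with $J(y)\in\G$ for all $y\in\R^2$. Let $y_0\in\R^2$, $0<\eta<\min\{1,T\}$ and $\varepsilon>0$. Then there are $h\in(0,\eta)$ and a regular solution $(\rho_{\rm new},u_{\rm new})$ such that:
\begin{enumerate}[{\rm(i)}]
\item its distance from $(\rho,u)$ is at most $\varepsilon$;
\item $\rho_{\rm new}(t)$ and $u_{\rm new}(t)$ are $(\eta,h)$-rough at $X(t,y_0)$ for every $t\in[\eta,T]$;
\item all its jets belong to $\G$.
\end{enumerate}
\end{lem}

\begin{proof}
System \eqref{eq:SB} is translation invariant, so we take $y_0=0$. The given solution and $\eta$ are fixed. We use a parameter $\nu\to0$ and a tuning parameter $\mu\in[2,3]$, and all estimates are uniform in $\mu$. We build four solutions in succession, with jets $J^{(i)}(y)$ holomorphic on $S_{r_i}$. Each is at distance $o(1)$ from the previous one, which gives (i). We write $J^{(i)}(0)=(F^{(i)},G^{(i)})$ and $\Pi^{(i)}=\Pi_{J^{(i)}(0)}$.

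\medskip\noindent\textbf{Step 1: Preparation.}
Finitely many waves take $J(0)$ to a prepared jet $(F^\star,G^\star)$. Let $A=\partial_t^4F^\star_{21}(0)/24>0$. We add one more wave, with direction $e_2$ and amplitude $2\mu A\nu^2$.

We realize these waves one after the other by Lemma \ref{lem:split}, with $P=\nu^{-3}$. All the jets involved are bounded on their strips by a constant $P_0-1$ independent of $\nu$. So tameness holds with $R_0=0$. We obtain $J^{(1)}$, with $\log(1/r_1)\le\nu^{-C_q}$ and
\begin{equation}\label{eq:J1}
J^{(1)}(0)=(F^\star,G^\star)+O(\nu^2),\qquad\ddot F^{(1)}_{21}(0)=-2\mu A\nu^2+O(\nu^3).
\end{equation}
By Cauchy's estimates, $|\Pi_{J^{(1)}(y)}|\le\kappa^2/4$ for $|y|\le c_0r_1$, with $c_0>0$ independent of $\nu$. From now on $R_0=2^{-n_0}c_0r_1$.

The waves inserted in Steps 2 and 5 are $o(1)$ for $|y|\ge R_0$, by the Gaussian bound in \eqref{eq:form}. They therefore preserve $P_0$-tameness as soon as Lemma \ref{lem:press} applies to them.

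\medskip\noindent\textbf{Step 2: The first wave.}
On $J^{(1)}(0)$ we take the wave with
\[
\bo=(1,A\nu^4),\qquad\alpha=-S,\qquad S=\nu^{-20}.
\]
Then $b=e_1+O(\kappa^3)$ in $C^4$, $c=O(\kappa^3)$, and $\gamma=Sg$, where
\[
\partial_t(|b|^2\dot g)=b_2(1+cg),\qquad g(0)=\dot g(0)=0 .
\]
In particular
\begin{equation}\label{eq:g1}
\dot g=O(\kappa^3)\,t,\qquad g=O(\kappa^3)\,t^2 .
\end{equation}
By \eqref{eq:varpi}, $-2S\le\varpi\le-S/2$. So Lemmas \ref{lem:split} and \ref{lem:press} apply with $P_2=S^{20}$. They give a tame solution with jets $J^{(2)}=O(S)$ and $\log(1/r_2)\le\nu^{-C_q}$. These jets depend continuously on $\mu$.

We need more information on $g$. We have $b_2=F^{(1)}_{21}+A\nu^4F^{(1)}_{22}$. By \eqref{eq:J1} and Taylor's formula, $\nu^{-4}b_2(\nu\tau)\to A(1-\mu\tau^2+\tau^4)$ locally uniformly. Hence
\begin{equation}\label{eq:g2}
\nu^{-6}g(\nu\tau)\to Ag_\mu(\tau)\ \text{ in }C^2_{\rm loc}([0,\infty)),\qquad g_\mu(\tau)=\frac{\tau^2}2-\frac{\mu\tau^4}{12}+\frac{\tau^6}{30}.
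\end{equation}
Since $\mu\le3$, we have $g_\mu\ge\tau^2/32$. On $[0,T]$ we also have $|b_2|\lesssim\nu^4+t^4$ and $b_2\ge c_1t^4-O(\nu^2t^2)$, with $c_1>0$. Using \eqref{eq:g2} for bounded $t/\nu$ and these bounds for large $t/\nu$, we get
\begin{equation}\label{eq:g3}
g\asymp t^2(\nu^4+t^4),\qquad|\dot g|\lesssim g/t,\qquad|\ddot g|\lesssim g/t^2\qquad\text{on }(0,T].
\end{equation}
Finally, $b_2\to F^\star_{21}$, which is increasing. So $B=\I F^\star_{21}$ is convex, and $\I B\le tB/2$. On $[\eta/4,T]$, the functions $\dot g$ and $g$ equal $B$ and $\I B$ up to factors $1+O(\kappa^3)$. Thus
\begin{equation}\label{eq:g4}
\dot g/g\ge1.9/t\qquad\text{on }[\eta/4,T].
\end{equation}

\medskip\noindent\textbf{Step 3: The second wave and the first burst.}
On $J^{(2)}(0)$ we take the wave with direction $e_2$ and an amplitude $\alpha'>0$ to be chosen. We mark the associated quantities with a prime, and we put $Z'=\dot\Theta'/\Theta'$. Lemma \ref{lem:amp} applies. With $d=F^{(1)}e_2=e_2+O(\kappa^3)$,
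\begin{equation}\label{eq:b'}
b'=d-Sgb+O(S^{-20})\ \text{ in }C^4,\qquad c'=S+O(1).
\end{equation}
So $|b'|$ is comparable to $1+Sg$, with absolute constants. The error in \eqref{eq:b'} and $d_1$ are $O(t^2)$, and $t^2=o(Sg)$. Also $\det(d,b)=-1$. Therefore
\begin{equation}\label{eq:det}
b_1'\le-\tfrac12Sg,\qquad\det(b',\dot b')=S\dot g+O(\kappa^3)(1+Sg+S^2g^2).
\end{equation}

Let $t_1=\nu^9$. On $[0,t_1]$, \eqref{eq:g3} gives $b'=e_2+o(1)$ and $|\ddot b'|=o(S)$. Since $\partial_t^2|b'|\ge-|\ddot b'|$, the first formula in \eqref{eq:Q} gives $Q'\ge S/4$ there. Note that $\sqrt S\,t_1=1/\nu$. Lemma \ref{lem:amp}(iii) and the Riccati equation give
\begin{equation}\label{eq:burst1}
\phi'(t)\le4e^{-1/(4\nu)}\phi'(t_1)\ \text{ for }t\le t_1/2,\qquad R'(t_1)\ge1/t_1 .
\end{equation}

On the whole of $[0,T]$ we use the second formula in \eqref{eq:Q}. We have
\[
\Pi^{(2)}=\Pi^{(1)}+\varpi\hat\xi\hat\xi^T+o(1),\qquad\xi\cdot b'=-1+o(1),\qquad|\partial_t\hat b'|=|\det(b',\dot b')|/|b'|^2,
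\]
and $\dot g^2\lesssim g$. Hence
\begin{equation}\label{eq:Q'}
Q'\le\kappa^2/2+O\big(S(1+Sg)^{-2}\big).
\end{equation}
Now $Z'=R'-\partial_t\log|b'|$. We bound $R'$ by Lemma \ref{lem:amp}(i), and by (ii) on $[t/2,t]$. This gives, with an absolute constant $C_0$,
\[
|Z'|\le C_0\Big(1+\frac1t+\frac{|\dot g|}g\Big)+O\Big(\frac{\sqrt S}{1+Sg}\Big).
\]
By \eqref{eq:g1}, $|Z'|g\le1$. For $t\ge t_1/2$, \eqref{eq:g3} gives $|Z'|\lesssim\sqrt S$, $Sg\gtrsim\nu^2$ and $|\dot g|\lesssim\nu\sqrt S\,g$. By \eqref{eq:det}, on this range $|Z'\det(b',\dot b')|/c'\le(O(\kappa^3)+o(1))Sg$. Since $\dot\gamma'=-\dot\Theta'/c'$, we conclude that
\begin{equation}\label{eq:sign}
\varpi'=\Theta'\Big(b_1'-\frac{2Z'}{c'}\det(b',\dot b')\Big)<0\qquad\text{on }[t_1/2,T].
\end{equation}

\medskip\noindent\textbf{Step 4: Tuning.}
For $t\ge\nu^2$ we have $Sg\gtrsim\nu^{-12}$, so $Q'\le\kappa^2$ by \eqref{eq:Q'}. Lemma \ref{lem:amp}(ii) then bounds $R'$ from above. For a lower bound, compare $R'$ with $\kappa\cot\kappa t$ from time $t_1$ on, using \eqref{eq:burst1}. We obtain
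\begin{equation}\label{eq:R'}
\frac1t-\kappa\le R'(t)\le\frac1{t-\nu^2}+\kappa\qquad(t>\nu^2).
\end{equation}
For $t\ge\nu/2$, \eqref{eq:b'} gives
\begin{equation}\label{eq:logb}
\partial_t\log|b'|=\dot g/g+O(\kappa^3).
\end{equation}
Together with \eqref{eq:g2}, this shows that, uniformly for $\tau\in[\frac12,3]$,
\[
\nu Z'(\nu\tau)\to\frac1\tau-\frac{\partial_\tau g_\mu}{g_\mu}=-\frac\tau{g_\mu}\Big(\frac12-\frac{\mu\tau^2}4+\frac{\tau^4}6\Big).
\]
The last bracket is positive at $\tau=\frac12$ and at $\tau=3$ for every $\mu\in[2,3]$. It is positive everywhere if $\mu=2$, and it equals $-\frac13$ if $\mu=3$ and $\tau^2=2$.

So the maximum of $Z'$ on $[\nu/2,3\nu]$ is negative for $\mu=2$ and positive for $\mu=3$. It is continuous in $\mu$, and we choose $\mu$ so that it is zero. The maximum is then attained at an interior point $t_*$. Using $\partial_t(|b'|^2\dot\Theta')=c'b_2'\Theta'$, we get the exact identities
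\begin{equation}\label{eq:tangent}
\dot\Theta'(t_*)=\ddot\Theta'(t_*)=0,\qquad b_2'(t_*)=0 .
\end{equation}

\medskip\noindent\textbf{Step 5: Insertion of the second wave.}
Choose $\alpha'$ so that
\[
\Theta'(t_*)=\Gamma:=\nu^{-m},
\]
where $m$ is a large constant depending only on $q$. By \eqref{eq:R'} and Lemma \ref{lem:amp}(i), $\max\phi'\lesssim\nu^{-1}\phi'(t_*)$. With the differential equation, this gives
\begin{equation}\label{eq:size}
\max\phi'+\|\Theta'\|_{C^4}+\|\Delta'\|+\max|\varpi'|\le\nu^{-C}\Gamma\le\Gamma^2 .
\end{equation}
On $[\eta/4,T]$ we have $|b'|\gtrsim\nu^{-6}|b'(t_*)|$. Using also \eqref{eq:g4}, \eqref{eq:R'} and \eqref{eq:logb}, we get
\begin{equation}\label{eq:late}
\Theta'\le\Gamma/2\quad\text{and}\quad\dot\Theta'<0\qquad\text{on }[\eta/4,T].
\end{equation}

We apply Lemma \ref{lem:glue} with the weight of Lemma \ref{lem:amp}(iv) and
\[
P_3=\Gamma^8,\qquad a=P_3^{-L},\qquad\lambda=P_3/a .
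\]
This is allowed because $\alpha'/w(0)=\max\phi'\le\lambda a$. The error in the jets is at most $1/P_3$. By \eqref{eq:burst1}, $\alpha'$ is smaller than every power of $\nu$, and so is $\varpi'$ on $[0,t_1/2]$. Hence the new solution is at distance $o(1)$ from the previous one. By \eqref{eq:sign} and Lemma \ref{lem:press}, it is tame. Its jets satisfy $J^{(3)}=O(\Gamma^2)$. For small $\nu$,
\begin{equation}\label{eq:r3}
\log(1/r_3)\le\nu^{-C_q},\qquad\text{with }C_q\text{ independent of }m .
\end{equation}

\medskip\noindent\textbf{Step 6: The third wave and the second burst.}
On $J^{(3)}(0)$ we take a wave of positive amplitude with direction
\[
\bo''=(G^{(2)})^\perp+(\alpha'-\Gamma)e_2,
\]
and we mark its quantities with two primes. Put $\sk=F^{(2)}(G^{(2)})^\perp$. Then $\|\sk\|_{C^4}\lesssim S^2$ and $\det(b',\sk)=c'$. Since $e_1\cdot\bo''=-c'$ and $J^{(3)}(0)=J^{(2)}(0)+(\gamma'b'e_1^T,\alpha'e_1)+O(\Gamma^{-8})$, we have
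\begin{equation}\label{eq:b''}
b''=\sk+(\Theta'-\Gamma)b'+O(\Gamma^{-7})\ \text{ in }C^4,\qquad c''=-\Gamma c'+O(\Gamma^{-7}).
\end{equation}

\emph{Near $t_*$.} By \eqref{eq:tangent} and \eqref{eq:det}, $-\sk_2(t_*)=c'/|b_1'(t_*)|\gtrsim1$. For $|t-t_*|\le\Gamma^{-2/5}$, \eqref{eq:tangent} and \eqref{eq:size} give
\[
|b''-\sk(t_*)|\le\nu^{-C}\Gamma^{-1/5},\qquad|\ddot b''|\le\nu^{-C}\Gamma^{3/5}.
\]
If $m$ is large, then on this interval $c''b_2''\gtrsim\Gamma$ and $1\lesssim|b''|\lesssim S^2$. So the first formula in \eqref{eq:Q} gives $Q''\ge\Gamma^{19/20}$. By Lemma \ref{lem:amp}(i) and (iii),
\begin{equation}\label{eq:burst2}
\phi''(0)\le\exp(-\Gamma^{1/20})\max\phi''.
\end{equation}

\emph{Late times.} On $[\eta/4,T]$, \eqref{eq:late} and \eqref{eq:b''} give
\[
b''=-(\Gamma-\Theta')\big(b'+O(\nu^{-C}/\Gamma)\big),
\]
with the error measured in $C^1$. We have $\Pi^{(3)}=\Pi^{(2)}+\varpi'\hat\xi'(\hat\xi')^T+o(1)$, and $|\varpi'|(\hat\xi'\cdot\hat b'')^2\le\nu^{-C}/\Gamma$ because $\xi'\cdot b'=0$. So the second formula in \eqref{eq:Q} gives $Q''=Q'+o(1)\le4\kappa^2$. For $t\in[\eta,T]$ we conclude from Lemma \ref{lem:amp}(ii), \eqref{eq:g4}, \eqref{eq:logb} and \eqref{eq:late} that
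\[
R''(t)\le2\kappa+\frac4{3t}\le\frac{1.4}t,\qquad\partial_t\log|b''|\ge\frac{1.8}t .
\]
Together with Lemma \ref{lem:amp}(i), this gives
\begin{equation}\label{eq:persist}
\phi''(t)\gtrsim\max\phi''\quad\text{and}\quad|\dot\Theta''/\Theta''|\ge0.4/T\qquad\text{on }[\eta,T].
\end{equation}

We normalize $\bo''$, which does not affect \eqref{eq:burst2} and \eqref{eq:persist}. We apply Lemma \ref{lem:glue} with the weight of Lemma \ref{lem:amp}(iv), with $P_4$ a large absolute power of $\Gamma$, and with
\[
a=P_4^{-L},\qquad\lambda=\exp(\Gamma^{1/20}/4),\qquad\alpha''=\lambda a\,w(0).
\]
This defines $(\rho_{\rm new},u_{\rm new})$, with jets $J^{(4)}$. By \eqref{eq:burst2}, $\alpha''\le\lambda^{-3}$, so the distance from the previous solution is $o(1)$.

We have $\max\phi''=\lambda a$ and $|b''|+|c''|\lesssim\Gamma^2$. So \eqref{eq:persist} gives, on $[\eta,T]$,
\[
\Theta''=\frac{\phi''}{|b''|}\ge\frac{\lambda a}{P_4},\qquad|\dot\gamma''b''|=\frac{|\dot\Theta''|}{\Theta''}\,\frac{\phi''}{|c''|}\ge\frac{\lambda a}{P_4}.
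\]
We take $m>20C_q$, with $C_q$ from \eqref{eq:r3}. Then $\log(1/(a\ell))=o(\log\lambda)$, and Lemma \ref{lem:glue}(c) applies with $\eta/2$ in place of $\eta$. The trajectory of the label $0$ has moved by $o(1)$ during the construction. This proves (ii) with $h=1/\lambda$.

\medskip\noindent\textbf{Step 7: The new jets belong to $\G$.}
Fix $y\in\R^2$. We remove the waves in reverse order, using Lemma \ref{lem:undo}. By tameness, each of $J^{(2)}(y)$ and $J^{(3)}(y)$ is bounded by $P_0$ or satisfies $\Pi\le\kappa^2$. So in both cases the constant $K$ of that lemma is polynomial in the size of the jet.

By Lemma \ref{lem:glue}(a), $\|(J^{(4)}(y)-J^{(3)}(y))\bo''\|\le1/P_4$. So one wave brings $J^{(4)}(y)$ within $\Gamma^C/P_4\le1/P_3$ of $J^{(3)}(y)$. On the vector $e_2$, the resulting jet agrees with $J^{(2)}(y)$ up to $O(1/P_3)$, because $\Delta'e_2=0$. So a second wave brings it within $S^C/P_3\le1/P_2$ of $J^{(2)}(y)$, if $m$ is large. In the same way a third wave brings it within $O(1/P_2)$ of $J^{(1)}(y)$. Finitely many further waves bring it within $O(\nu^3)$ of $J(y)$.

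These bounds are uniform in $y$. The jets $J(y)$, together with their limit $(\Id,-e_2)$, form a compact subset of $\G$. By Lemma \ref{lem:G}, if $\nu$ is small then $J^{(4)}(y)\in\G$ for all $y$. This proves (iii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\textbf{Step 1: The sequence.}
Let $(y_n)$ be a sequence that visits every nonempty open subset of $\R^2$ infinitely often. Let $\eta_n\to0$, with $0<\eta_n<\min\{1,T\}$. We start from $(\rho_0,u_0)=(-x_2,0)$, whose jets lie in $\G$ by Lemma \ref{lem:G}.

We obtain $(\rho_n,u_n)$, with flow $X_n$ and scale $h_n$, by applying Lemma \ref{lem:ind} to $(\rho_{n-1},u_{n-1})$ with $y_n$, $\eta_n$ and
\[
\varepsilon_n=2^{-n}\min_{0\le k<n}\big\{\epsilon,\ h_k/10,\ e^{-L_kT}\big\}.
\]
Here $h_0=1$ and $L_k=\|\nabla u_k\|_{L^\infty_{t,x}}+\|\nabla(\rho_k+x_2)\|_{L^\infty_{t,x}}$.

Then $\rho_n(0)+x_2$ converges in $B^2_{2,q}$ to a function $\rho_{\rm in}$ of norm at most $\epsilon$. Also $(\rho_n,u_n,X_n)$ converges uniformly to a continuous limit $(\rho,u,X)$, and
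\begin{equation}\label{eq:tail}
\|(\rho-\rho_n,u-u_n)\|_{L^\infty}\le h_n/10,\qquad\|\rho(0)-\rho_n(0)\|_{L^2}\lesssim2^{-n}e^{-L_nT}.
\end{equation}

\medskip\noindent\textbf{Step 2: Existence and uniqueness.}
We use the relative energy argument, as in \cite{BDS}. Let $(\tilde\rho,\tilde u)$ be any admissible solution on $[0,T']$ starting from rest. Put $\varrho=\tilde\rho-\rho_n$ and $v=\tilde u-u_n$. We test its equations with $(\rho_n+x_2,u_n)$, and use \eqref{eq:energy} and the conservation of energy for $(\rho_n,u_n)$. This gives
\[
\|(\varrho,v)(t)\|_{L^2}^2\le\|\varrho(0)\|_{L^2}^2-2\int_0^t\!\!\int(v\cdot\nabla u_n)\cdot v+\varrho\,v\cdot\nabla(\rho_n+x_2).
\]
By Gr\"onwall's lemma,
\begin{equation}\label{eq:ws}
\|(\tilde\rho-\rho_n,\tilde u-u_n)(t)\|_{L^2}\le e^{L_nT}\|\tilde\rho(0)-\rho_n(0)\|_{L^2}.
\end{equation}
Take $(\tilde\rho,\tilde u)=(\rho_k,u_k)$ with $k>n$. The right-hand side is $O(2^{-n})$, so $(\rho_n+x_2,u_n)$ converges in $C([0,T];L^2)$. The limit is a weak solution and conserves energy. This proves (i).

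For any admissible solution with datum $\rho_{\rm in}$, the right-hand side of \eqref{eq:ws} tends to zero by \eqref{eq:tail}. This proves (iii).

\medskip\noindent\textbf{Step 3: Total loss of regularity.}
Fix $t\in(0,T]$, $s\in(0,1)$ and a disk $B=B_{3r}(x_0)$. Suppose that $f\in W^{s,1}(B)$, where $f$ is $\rho(t)$ or $u(t)$. Let $V\in C^1_c(B_{2r}(x_0))$ satisfy $|V|\le h<r/2$ and $|\dv V|\le1$. If $f_h$ is the mollification of $f$ at scale $h$, then
\begin{equation}\label{eq:upper}
\Big|\int f\dv V\Big|\le\|f-f_h\|_{L^1(B_{2r}(x_0))}+h\|\nabla f_h\|_{L^1(B_{2r}(x_0))}\lesssim h^s\|f\|_{W^{s,1}(B)} .
\end{equation}

The map $X(t,\cdot)$ is continuous and differs from the identity by a bounded function. By Brouwer's theorem it is onto. So the preimage of $B_r(x_0)$ is open and nonempty, and it contains $y_n$ for infinitely many $n$. For large such $n$ we have $\eta_n\le t$ and $B_{\eta_n}(X_{n-1}(t,y_n))\subset B_{2r}(x_0)$.

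By Lemma \ref{lem:ind}(ii) and \eqref{eq:tail}, for these $n$ there are fields $V_n$ as above, with $h=h_n$, such that
\[
\Big|\int f\dv V_n\Big|\ge h_n^{\eta_n}-\frac\pi{10}h_n\ge\frac12h_n^{\eta_n}.
\]
Since $h_n\to0$ and $\eta_n\to0$, this contradicts \eqref{eq:upper}. This proves (ii) for $s<1$, and hence for all $s>0$. \qed

\end{document}
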